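# Competitive erosion in higher dimensions: growth exponent and scaling limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blue and red particles are released alternately from the origin of $\mathbb Z^d$. Each performs simple random walk until it finds a nonzero site not of its own color, and paints that site. Ganguly, Levine and Sarkar found the scaling limit for $d=1$. For $d\ge2$ they predicted that $n$ particles color about $n^{d/(2d+2)}$ sites, and they observed coherent territories in simulations. We prove both statements in every dimension $d\geq 2$, as consequences of a full scaling limit. The rescaled coloring converges in law, strongly in $L^1$, to the unique solution of a free boundary problem driven by a Brownian dipole.

## 1. Introduction

### The model and previous results

Each site of $\mathbb Z^d$ is blue ($+1$), red ($-1$) or uncolored ($0$). Start from $\sigma_0\equiv0$. The $k$th particle has color $c_k=(-1)^{k+1}$. It follows an independent simple random walk $S^k$ from $0$ until time
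$$\tau_k=\min\{j: S^k_j\ne0,\ \sigma_{k-1}(S^k_j)\ne c_k\}.$$
It then gives its color to $X_k=S^k_{\tau_k}$, which produces the coloring $\sigma_k$. Put
$$A_n=\{\sigma_n\neq0\},\qquad T_n=\sum_{k\le n}\tau_k,\qquad M_n=\sum_{k\le n}c_kX_k,\qquad r=r_n=n^{1/(2d+2)}.$$

Competitive erosion was introduced by Propp as a two-color version of internal DLA [LBG]. With well-separated sources the interface is asymptotically deterministic. This was proved on the cylinder in [GLPP] and in planar domains in [GP].

For the common source considered here, Ganguly, Levine and Sarkar [GLS] treated $d=1$. They proved that $|A_n|/n^{1/4}$ converges in law, and they described the limiting coloring by alternating extrema of Brownian motion. Their proof uses a combinatorial constraint that has no analogue for $d\ge2$.

In their last section they predict $|A_n|\asymp n^{d/(2d+2)}$ for $d\geq2$, and they pose the problem of finding a Lyapunov function that proves the coherence of the territories. To my knowledge both problems have remained open. I know of no earlier proof even that $|A_n|=o(n)$ for $d\ge2$.

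### Results

Throughout, $d\ge2$. We first define the limit.

Call a function on an interval *piecewise monotone* if the interval is a finite union of subintervals on which the function is weakly monotone. Suppose $t\mapsto w_t(x)$ is continuous and piecewise monotone. Let $f[w]_t(x)$ and $\sigma[w]_t(x)$ be the directions, $\pm1$, of its *first* and *last* nonconstant monotone pieces in $[0,t]$. Set both to $0$ if it is constant on $[0,t]$. Put $\mu[w]=\frac12(\sigma[w]+f[w])$.

**Definition.** Let $W:[0,T]\to\mathbb R^d$ be continuous, with $W_0=0$. An *erosion flow driven by $W$* is a continuous function $w$ on $[0,T]\times(\mathbb R^d\setminus\{0\})$, vanishing at $t=0$ and outside a bounded set, such that:

- **(F1)** For every $\varepsilon>0$, the curve $t\mapsto w_t$ has finite length in the supremum norm on $\{|x|\ge\varepsilon\}$.
- **(F2)** For a.e. $x$, the function $t\mapsto w_t(x)$ is piecewise monotone.
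- **(F3)** For every $t$, $w_t\in L^1(\mathbb R^d)$ and, as distributions,
$$\Delta w_t=\mu[w]_t+W_t\cdot\nabla\delta_0 .$$

One should think of $w$ as the number of blue visits minus the number of red visits. Then $\sigma[w]$ is the current color and $f[w]$ is the first color.

**Theorem 1 (uniqueness).** *Every continuous path drives at most one erosion flow.*

For $t\in[0,1]$ and $x\in\mathbb R^d$, set
$$\sigma^n_t(x)=\sigma_{\lfloor nt\rfloor}(\lfloor r_nx\rfloor),\qquad W^n_t=n^{-1/2}M_{\lfloor nt\rfloor}.$$

**Theorem 2 (scaling limit).** *There is $\alpha=\alpha(d)\in[1,\infty)$ such that $T_n/n\to\alpha$ in probability. Let $(W_t)_{t\le 1}$ be Brownian motion in $\mathbb R^d$ with covariance $(\alpha t/d)I$. Almost surely $W$ drives an erosion flow $w$. The field $\Sigma=\sigma[w]$ is a measurable function of $W$ with values in $C([0,1];L^1(\mathbb R^d))$, and*
$$(W^n,\sigma^n)\Longrightarrow(W,\Sigma)$$
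*in the Skorokhod space of paths in $\mathbb R^d\times L^1(\mathbb R^d)$, where $L^1$ carries the norm topology.*

**Corollary 3.** *Let $\mathcal A=\{\Sigma_1\ne0\}$.*

1. *(Growth.) $|A_n|/n^{d/(2d+2)}\Rightarrow|\mathcal A|$. This random variable is a.s. positive and finite, and it is not constant.*
2. *(Radius.) The quantity $r_n^{-1}\max_{x\in A_n}|x|$ and its reciprocal are tight.*
3. *(Territories.) A.s. both $\{\Sigma_1=1\}$ and $\{\Sigma_1=-1\}$ have positive volume. For any $\rho_n=o(r_n)$,*
$$\max_{|z|\le\rho_n}\frac{\#\{x:\sigma_n(x+z)\ne\sigma_n(x)\}}{|A_n|}\to0\quad\text{in probability}.$$
4. *(Symmetry.) The law of $\Sigma$ is invariant under $O(d)$, and $\Sigma_t$ has the law of $\Sigma_1(t^{-1/(2d+2)}\,\cdot)$.*

Unlike in $d=1$, the limit is characterized by an equation rather than by an explicit formula. We do not address the regularity of the boundaries of the territories.

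### Method

The main tool is a Lyapunov function. View the configuration as a signed charge with potential $v$. We use the least Dirichlet energy of a function lying in the tube $[v-\phi,v+\phi]$, where $\phi$ is the potential of a uniformly charged ball about the origin. The minimizer is harmonic in that ball, so it is insensitive to the many particles that stop near the origin. Its charge always has the sign of the true charge, so the drift is dissipative. Section 3 uses this to bound the number of particles that travel far. Section 5 uses the same functional in the continuum to prove uniqueness despite the singular source.

The minimizer is a higher-dimensional version of the taut string (see [LS]). The walk $M_n$ is a variant of the signed sum of positions of [GLS]. Describing a growth limit through its odometer follows Levine and Peres [LP]. Erosion flows are related to two-phase quadrature domains [GS] and to rate-independent systems [MR], but we use no results from those theories.

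## 2. Preliminaries

Constants $C$ depend only on $d$ unless subscripts say otherwise. Let $B_s$ be the open ball of radius $s$ about $0$, and let $D_s=B_s\cap\mathbb Z^d$. Write $Lh(x)=\frac1{2d}\sum_{y\sim x}(h(y)-h(x))$.

Fix $R\ge2$ and put $D=D_R$. Let $\mathcal H$ be the space of functions vanishing off $D$. Write
$$\langle g,h\rangle=\sum_Dgh,\qquad \mathcal E(g,h)=\langle g,-Lh\rangle,\qquad \mathcal E(h)=\mathcal E(h,h).$$
Let $Gg\in\mathcal H$ be the solution of $-LGg=g$ on $D$. We use the following standard facts [LL].

- **(P1)** If $g\ge0$ and $Lg\ge0$ on $x+D_s$, with $s\geq1$, then $g(x)\le Cs^{-d}\sum_{x+D_s}g$.
- **(P2)** $\|G1_{D_\varepsilon}\|_\infty\le C\varepsilon^2\log(eR/\varepsilon)$ for $1\le\varepsilon\le R$.
- **(P3)** The exit time from $D$ has mean at most $(R+1)^2$ and second moment at most $CR^4$. Also $\sum h^2\le CR^2\mathcal E(h)$ for $h\in\mathcal H$.
- **(P4)** $\mathbb P(S_j=x)\le Cj^{-d/2}$. Hence the expected exit time from any set of at most $m$ sites, $m\ge1$, is at most $Cm^{2/d}$.

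Say that particle $k$ *reaches $s$* if $\max_{j\le\tau_k}|S^k_j|\ge s$. In the *$R$-process*, a particle that reaches $R$ stops without painting anything. The $R$-process agrees with the original process until this first happens. **Through Lemma 9 we work with the $R$-process.**

Let $\mathcal F_k$ be generated by the first $k$ walks. Define
$$u_k(x)=\mathbb E\big[\#\{j<\tau_k:S^k_j=x\}\mid\mathcal F_{k-1}\big],\qquad U^\pm_n=\sum_{k\le n,\ c_k=\pm1}u_k .$$
By optional stopping, every function $h$ satisfies
$$\mathbb E[h(X_k)-h(0)\mid\mathcal F_{k-1}]=\langle u_k,Lh\rangle.\tag{2.1}$$
In particular $Lu_k\ge0$ on $\mathbb Z^d\setminus\{0\}$, and $\mathbb E|X_k|^2=\mathbb E\tau_k$.

Let $f_n(x)$ be the first color given to $x$, or $0$ if $x$ is uncolored at time $n$. Define the *charge*
$$\mu_n=\sum_{k\le n}c_k(\delta_{X_k}-\delta_0).$$
The particles that stop at a given site of $D$ alternate in color. Hence $\mu_n=\frac12(\sigma_n+f_n)$ on $D\setminus\{0\}$. Also $\mu_n(0)$ is $-1$ for odd $n$ and $0$ for even $n$. It follows that $|\mu_n|\le1$ on $D$, and that
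$$c_k\,\mu_{k-1}(x)\ge0\quad\text{whenever }u_k(x)>0.\tag{2.2}$$

Fix $n$. Let $\Phi(s)$ be the expected number of the first $n$ particles that reach $s$, and let $\Theta(s)=\mathbb E\sum_{|x|\ge s}(U_n^++U_n^-)(x)$. For $s\ge2$,
$$(s-1)^2\,\Phi(2s)\le\Theta(s)\le(R+1)^2\,\Phi(s).\tag{2.3}$$
The upper bound follows from (P3). For the lower bound, note that $h(x)=(|x|-s-1)_+^2$ satisfies $Lh\le1_{\{|x|\ge s\}}$. Apply optional stopping at the time when the particle stops or reaches $2s$.

## 3. The Lyapunov function and the flux estimate

Fix $10\le\varepsilon\le R$ and put $\phi=G1_{D_\varepsilon}$. For $v\in\mathcal H$ define
$$F(v)=\min\{\mathcal E(y):y\in\mathcal H,\ |y-v|\le\phi\}.$$
Let $v_k=G\mu_k$. Let $y_k$ be the minimizer for $v_k$, and put $\nu_k=-Ly_k$ on $D$.

**Lemma 4.** *At every site of $D$, $\nu_k$ lies between $0$ and $\mu_k$. Moreover $\nu_k=0$ on $D_\varepsilon$.*

*Proof.* Suppose $\nu_k(x)>0$. Lowering $y_k(x)$ would decrease the energy, so $y_k(x)=v_k(x)-\phi(x)$. The nonnegative function $y_k-v_k+\phi$ vanishes at $x$, so its Laplacian at $x$ is nonnegative. This says
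$$0<\nu_k(x)\le\mu_k(x)-1_{D_\varepsilon}(x).$$
The case $\nu_k(x)<0$ is symmetric. Both claims follow, since $|\mu_k|\le1$. ∎

Let $\mathcal H_\varepsilon=\{h\in\mathcal H:Lh=0\text{ on }D_\varepsilon\}$, and let $P$ be the $\mathcal E$-orthogonal projection onto it. The orthogonal complement consists of the functions supported in $D_\varepsilon$. Hence $Ph=h$ off $D_\varepsilon$. Put
$$g_k=G(\delta_{X_k}-\delta_0),\qquad N=\sum_{k\le n}\mathbb E\,\mathcal E(Pg_k),\qquad \xi_n=v_n+U_n^+-U_n^-.$$

**Lemma 5.** *We have*
$$\mathbb E\,\mathcal E(y_n)+2\,\mathbb E\sum_{k\le n}\langle u_k,|\nu_{k-1}|\rangle\le N,\qquad \mathbb E\,\mathcal E(P\xi_n)\le N,\tag{3.1}$$
$$N\le C\varepsilon^{-d}\,\mathbb ET_n+CR\,\Phi(\varepsilon/2).\tag{3.2}$$

*Proof.* By (2.1), $\mathbb E[g_k\mid\mathcal F_{k-1}]=-u_k$. So $\xi_n=\sum_{k\le n}c_k(g_k+u_k)$ is a martingale, which gives the second bound in (3.1).

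Put $g=c_kg_k=v_k-v_{k-1}$ and $h=y_k-y_{k-1}$. By Lemma 4, $h\in\mathcal H_\varepsilon$. The function $y_{k-1}+g$ is admissible for $v_k$, so minimality of $y_k$ gives $\mathcal E(y_k,h)\le\mathcal E(y_k,g)$. Therefore
$$\begin{aligned}
F(v_k)-F(v_{k-1})&=2\mathcal E(y_k,h)-\mathcal E(h)\\
&\le2\mathcal E(y_{k-1},g)+2\mathcal E(h,Pg)-\mathcal E(h)\\
&\le2\langle\nu_{k-1},g\rangle+\mathcal E(Pg_k).
\end{aligned}$$
The conditional mean of $\langle\nu_{k-1},g\rangle$ is $-\langle u_k,c_k\nu_{k-1}\rangle$. By (2.2) and Lemma 4, this equals $-\langle u_k,|\nu_{k-1}|\rangle$. Summing over $k$ gives the first bound in (3.1).

For (3.2), note that
$$\mathcal E(Pg_k)=\sup_{h\in\mathcal H_\varepsilon,\ \mathcal E(h)\le 1}(h(X_k)-h(0))^2.$$
Join $0$ to $X_k$ by a shortest lattice path. Cauchy–Schwarz along this path gives $\mathcal E(Pg_k)\le CR$.

Now suppose $|X_k|<\varepsilon/2$. The discrete derivatives of $h$ are harmonic on $D_{\varepsilon-1}$. By (P1), their squares are at most $C\varepsilon^{-d}\mathcal E(h)$ along the path. So $\mathcal E(Pg_k)\le C\varepsilon^{-d}|X_k|^2$. Sum over $k$ and use $\mathbb E|X_k|^2=\mathbb E\tau_k$. ∎

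**Proposition 6 (flux estimate).** *Let $p=4d+8$. There is $\theta_0>0$ such that for $0<\theta\le\theta_0$, $R\ge R_0(\theta)$, $0<s\le R$ and all $n$,*
$$\Phi(s)\le C\,(R/s)^p\big(\theta R^d+\theta^{-d-1}R^{-d-2}\,\mathbb ET_n\big).$$

*Proof.* **Step 1: an inequality between scales.** Let $s\ge\varepsilon$.

Take $x\ne0$ with $u_k(x)>0$. Then $|\mu_{k-1}(x)|=1$ exactly when $c_k$ is the first color of $x$. So $\sum_{k\le n}u_k|\mu_{k-1}|\ge\min(U_n^+,U_n^-)$ off the origin. Hence, off the origin,
$$U_n^++U_n^-\le|U_n^+-U_n^-|+2\sum_{k\le n}u_k|\nu_{k-1}|+2\sum_{k\le n}u_k\big(|\mu_{k-1}|-|\nu_{k-1}|\big).$$
We sum over $|x|\ge s$, take expectations, and bound the three terms.

For the first term, $|U_n^+-U_n^-|\le|P\xi_n|+|y_n|+\phi$ off $D_\varepsilon$. By (P3), $(\sum|h|)^2\le CR^{d+2}\mathcal E(h)$ on $\mathcal H$. By (3.1), this term contributes at most $C\sqrt{R^{d+2}N}+CR^d\|\phi\|_\infty$.

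The second term contributes at most $N$, by (3.1).

For the third term, put $z=c_k(v_{k-1}-y_{k-1})$, so that $|z|\le\phi$. Wherever $u_k>0$ we have $|\mu_{k-1}|-|\nu_{k-1}|=-Lz\ge0$. Apply optional stopping to $z$ between the time when particle $k$ reaches $s$ and the time $\tau_k$. This gives
$$\sum_{|x|\ge s}u_k\big(|\mu_{k-1}|-|\nu_{k-1}|\big)\le2\|\phi\|_\infty\,\mathbb P(k\text{ reaches }s\mid\mathcal F_{k-1}).$$

Combine these bounds with (2.3) and $\sqrt{R^{d+2}N}\le\theta R^{d+2}+N/\theta$. For $\theta\le 1$ we obtain
$$s^2\Phi(2s)\le C\Big(\theta^{-1}N+\theta R^{d+2}+\|\phi\|_\infty\big(R^d+\Phi(s)\big)\Big).\tag{3.3}$$

**Step 2: closing the estimate.** Put
$$\delta=R^{-2d-2}\,\mathbb ET_n,\qquad\Psi=\sup_{0<s\le R}(s/R)^pR^{-d}\Phi(s)<\infty.$$
Since $\Phi\le n\le\mathbb ET_n$, the supremum over $s\le2R^{3/4}$ is at most $2^p\delta$.

Now let $R^{3/4}\le s\le R/2$. Put $a=s/R$ and $\ell=\log(e/a)$, and choose $\varepsilon=\theta s/\ell$. For large $R$ we have $\varepsilon\geq10$. By (P2), $\|\phi\|_\infty\le C\theta s^2$. By (3.2),
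$$R^{-d-2}N\le C\delta\Big(\frac{\ell}{\theta a}\Big)^d+CR^{-1}\Big(\frac\ell{\theta a}\Big)^p\Psi .$$
Multiply (3.3) by $a^{p-2}R^{-d-2}$. Since $a^{p-2-d}\ell^d\le C$ and $R^{-1}a^{-2}\le R^{-1/2}$, we get
$$\Psi\le C(\theta+\theta^{-d-1}\delta)+C\big(\theta+\theta^{-p-1}R^{-1/2}\log^pR\big)\Psi .$$
For small $\theta_0$ and large $R_0(\theta)$, the last term is at most $\Psi/2$. ∎

## 4. The clock and the radius

Let $t_m(\sigma,c)$ be the expected total number of steps of $m$ alternating particles in the $R$-process, started from the coloring $\sigma$ with first color $c$. Let $e(x)\le(R+1)^2$ be the expected exit time from $D$ starting at $x$, with $e=0$ off $D$.

**Lemma 7.** *If $\sigma$ and $\sigma'$ agree off $\{x\}$, then $|t_m(\sigma,c)-t_m(\sigma',c)|\le e(x)$.*

*Proof.* Induct on $m$, using the same walk for the first particle in both systems. If the two particles stop together, the new colorings still agree off $\{x\}$.

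Otherwise one particle stops at $x$, and this makes the two colorings equal. The other walks $\zeta$ further steps and stops at some site $x'$. The new colorings agree off $\{x'\}$. By optional stopping, $\zeta+e(x')$ has conditional mean $e(x)$. In both cases the induction hypothesis gives the claim. ∎

**Proposition 8.** *There is $\alpha\in[1,\infty)$ with the following property. Fix $K\geq1$ and let $R=Kr_n$. Then $T_{\lfloor nt\rfloor}/n\to\alpha t$ in $L^2$ for each $t\in[0,1]$.*

*Proof.* Let $a_m^R=\mathbb ET_m$ in the $R$-process. Lemma 7 and color symmetry give $|a^R_{m+m'}-a^R_m-a^R_{m'}|\le CR^{d+2}$. By Fekete's lemma there is $\alpha_R\ge1$ with
$$|a_m^R-\alpha_Rm|\le CR^{d+2}.\tag{4.1}$$

Let $R\le R'\le2R$. Consider the hybrid process in which the first $j$ particles obey the $R$-rule and the rest obey the $R'$-rule. Hybrids $j-1$ and $j$ differ only if particle $j$ reaches $R$. In that case their colorings after $j$ particles differ in at most one site. By Lemma 7 and Proposition 6, for large $R$,
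$$|a_m^{R'}-a_m^R|\le CR^2\big(R^d+R^{-d-2}a_m^R\big).$$
Divide by $m$ and let $m\to\infty$. This gives $|\alpha_{R'}/\alpha_R-1|\le CR^{-d}$. These errors are summable over dyadic scales, so $\alpha_R$ has a finite limit $\alpha$.

Finally, the $k$th increment of the Doob martingale of $T_m$ is
$$\tau_k+t_{m-k}(\sigma_k,c_{k+1})-t_{m-k}(\sigma_{k-1},c_{k+1})$$
minus its conditional mean. By Lemma 7 and (P3), $\operatorname{Var}T_m\le CmR^4$. For $R=Kr_n$, both $R^{d+2}$ and $R^4$ are $o(n)$. Together with (4.1), this proves the claim. ∎

The next lemma is a simple version of the thin-tentacle estimates for internal DLA [JLS].

**Lemma 9.** *Let $R$ be large and $\beta\in(0,1)$. The probability that at most $\beta R^d$ of the first $n$ particles reach $R/2$, while one of them reaches $R$, is at most $C\beta^{2/d}$.*

*Proof.* Put $m_j=2^{-j}\beta R^d$ and $h_j=bR\,2^{-j/(2d)}$, where $b=b(d)$ is chosen so that $\sum_{j\geq0}3h_j=R/2$. Put $s_0=R/2$ and $s_{j+1}=s_j+3h_j$. Let $N_j$ be the number of the first $n$ particles that reach $s_j$. Let $J$ be the first index with $m_J<1$. For $j<J$ we have $h_j\ge b\sqrt R\ge1$.

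Consider one of the first $\lfloor m_j\rfloor$ particles to reach $s_j$. It sees at most $m_j$ colored sites outside $D_{s_j}$. To reach $s_{j+1}$, it must first reach $s_j+h_j$ and then move a distance $h_j$ by the time it exits that set of colored sites. By (P4) and the martingale $|S_i-S_0|^2-i$, this has conditional probability at most
$$q_j=Cm_j^{2/d}/h_j^2\le C\beta^{2/d}2^{-j/d}.$$
Markov's inequality gives $\mathbb P(N_j\le m_j,\ N_{j+1}>m_{j+1})\le2q_j$. Sum over $j<J$, and note that $N_J\le m_J$ forces $N_J=0$. ∎

**Proposition 10.** *In the original process, for large $K$,*
$$\limsup_{n\to\infty}\mathbb P(A_n\not\subset D_{Kr_n})\le CK^{-1/d}.$$
*Moreover $T_n/n\to\alpha$ in probability, and $W^n\Rightarrow W$.*

*Proof.* Take $R=Kr_n$ and $\theta=1/K$. Propositions 6 and 8 give $\Phi(R/2)\le CR^d/K$ for large $n$. Markov's inequality and Lemma 9, with $\beta=K^{-1/2}$, give the first claim.

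So the original process agrees with the $Kr_n$-process up to time $n$, with probability close to one. By Proposition 8 and monotonicity, $T_{\lfloor nt\rfloor}/n\to\alpha t$ uniformly in $t$, in probability.

Concatenate the increments of the paths $(c_kS^k_j)_{j\le\tau_k}$. The result is a simple random walk $Z$, and $M_k=Z_{T_k}$. Donsker's theorem finishes the proof. ∎

## 5. Uniqueness of erosion flows

Let $\Omega$ be a ball about $0$, and put $\mathcal V=\{V\in H^1_0(\Omega):\Delta V\in L^\infty\}$. Functions in $\mathcal V$ belong to $H^2(\Omega)\cap C(\overline\Omega)$.

Let $V\in\mathcal V$. Let $\psi>0$ be a superharmonic function on $\Omega$ that is the sum of a constant and an element of $\mathcal V$. Let $Y=Y(V,\psi)$ minimize $\int|\nabla Y|^2$ over all $Y\in H_0^1$ with $|Y-V|\le\psi$. The Lewy–Stampacchia inequality for the two-obstacle problem [Tr, Chapter 4] states that
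$$\min(\Delta(V-\psi),0)\le\Delta Y\le\max(\Delta(V+\psi),0).$$
In particular $Y\in\mathcal V$, and $\Delta Y$ lies between $0$ and $\Delta V$ a.e. Among admissible functions in $\mathcal V$, the minimizer is characterized by the complementarity condition
$$(Y-V)\,\Delta Y=\psi\,|\Delta Y|\quad\text{a.e.}\tag{5.1}$$

$L^1$ contraction is familiar for Hele-Shaw flows; see for example [Ig]. The point of the next lemma is that it assumes no bound on the variation in time as $x\to0$.

**Lemma 11.** *Let $V_t\in\mathcal V$ for $t\in[a,b]$, with $\Delta V_t=\lambda_t$ and $\lambda$ bounded and jointly measurable. Suppose that:*

- *for every $\varepsilon>0$, $t\mapsto V_t$ is a continuous curve of finite length in $C(\overline\Omega\setminus B_\varepsilon)$;*
- *for a.e. $x$, the measure $\lambda_t(x)\,dV_t(x)$ on $[a,b]$ is nonnegative.*

*Then $\|\lambda_b\|_1\le\|\lambda_a\|_1$.*

*Proof.* Let $\Lambda=1+\sup|\lambda|$, and fix a small $\varepsilon>0$. Let $\phi\in\mathcal V$ solve $-\Delta\phi=\Lambda1_{B_\varepsilon}$. For $\eta\ge0$ put
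$$Y^\eta_t=Y(V_t,\phi+\eta),\qquad\nu^\eta_t=\Delta Y^\eta_t,\qquad F^\eta_t=\int|\nabla Y_t^\eta|^2 .$$
By the Lewy–Stampacchia inequality, $\nu^\eta_t$ lies between $0$ and $\lambda_t$ and vanishes on $B_\varepsilon$.

We claim that for $\eta>0$,
$$Y^\eta_t=Y(Y^0_t,\eta).\tag{5.2}$$
Call the right side $Y'$. It satisfies $|Y'-V_t|\le\phi+\eta$. Where $\pm\Delta Y'>0$, we have $Y'=Y_t^0\pm\eta$ and $\pm\nu^0_t>0$, hence $Y'=V_t\pm(\phi+\eta)$. So $Y'$ satisfies (5.1), which proves (5.2). It follows that $\nu_t^\eta$ lies between $0$ and $\nu^0_t$. Therefore $\nu^0_t-\nu_t^\eta$ lies between $0$ and $\lambda_t$.

By convexity of the energy and (5.1), for all $t$ and $t'$,
$$F^\eta_{t'}-F^\eta_t\ge-2\int\nu^\eta_t\,(Y^\eta_{t'}-Y^\eta_t)\ge-2\int_{\Omega\setminus B_\varepsilon}\nu_t^\eta\,(V_{t'}-V_t).\tag{5.3}$$
Reparametrize time so that $V$ is Lipschitz in $t$, uniformly off $B_\varepsilon$. Then $F^\eta$ is Lipschitz, by (5.3). Letting $t'\downarrow t$ and $t'\uparrow t$ in (5.3) gives $\frac d{dt}F^\eta_t=-2\int\nu_t^\eta\,\partial_tV_t$ for a.e. $t$. Since $\lambda\,\partial_tV\geq0$ a.e.,
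$$\frac d{dt}(F_t^0-F_t^\eta)=-2\int(\nu_t^0-\nu_t^\eta)\,\partial_tV_t\le0 .$$

By (5.2),
$$\frac{F^0_t-F^\eta_t}{2\eta}=\max_{\chi\in H^1_0,\ |\chi|\le1}\Big(\int\nu_t^0\chi-\frac\eta2\int|\nabla\chi|^2\Big)\longrightarrow\|\nu^0_t\|_1\quad\text{as }\eta\downarrow0 .$$
Hence $\|\Delta Y_b^0\|_1\le\|\nu_a^0\|_1\le\|\lambda_a\|_1$.

Now let $\varepsilon\to0$. Then $\|\phi\|_\infty\to0$, so $Y^0_b\to V_b$ uniformly. The $L^1$ norm of the Laplacian is lower semicontinuous under this convergence, which proves the lemma. ∎

**Proof of Theorem 1.** Let $w^1,w^2$ be erosion flows driven by $W$, and let $\Omega$ contain their supports. Put
$$v=w^1-w^2,\qquad \lambda=\mu[w^1]-\mu[w^2].$$
The dipoles cancel, so $v_t\in\mathcal V$ and $\Delta v_t=\lambda_t$.

Let $q$ be a bounded measurable function on $\Omega$. Lemma 11, applied to $v_t-\Delta^{-1}q$, shows that
$$(\lambda_t-q)\,dv_t\ge0\text{ on }[a,b]\text{ for a.e. }x\quad\Longrightarrow\quad\|\lambda_b-q\|_1\le\|\lambda_a-q\|_1.\tag{5.4}$$

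The remaining difficulty is that the two flows may give a point different first colors. Let $f^i=f[w^i]_T$ and $E=\{f^1f^2=-1\}$. Choose $g^i(x)\in\{-1,0,1\}$ with $g^i=f^i$ wherever $f^i\ne0$, and with $g^1=g^2$ off $E$.

The function $\pi^i_t=2\mu[w^i]_t-g^i$ equals $-g^i$ before $w^i$ first moves, and equals $\sigma[w^i]_t$ afterwards. So $|\pi^i|\le1$ and $\pi^i\,dw^i=|dw^i|$. Hence $(\pi^1-\pi^2)\,dv\ge0$. That is,
$$(\lambda_t-f^11_E)\,dv_t\ge0\quad\text{on }[0,T].\tag{5.5}$$

For $x\in E$, let $t_*(x)=\inf\{t:(w^1_t(x),w^2_t(x))\ne(0,0)\}$. Let $t^*(x)$ be the largest $t$ such that $f^1w^1$ and $f^2w^2$ are both nondecreasing on $[0,t]$ at $x$. By (F2), $t_*<t^*$ a.e. on $E$. On $E$ we have
$$f^1v=f^1w^1+f^2w^2,\qquad f^1\lambda=|\mu[w^1]|+|\mu[w^2]|.$$
Therefore, on $E$,
$$\lambda_t\,dv_t\ge0\ \text{ on }[0,t^*],\qquad f^1\lambda_t\ge1\ \text{ for }t\in(t_*,t^*].\tag{5.6}$$

Fix $m$ and put $t_j=jT/m$. For $1\le j\le m$ let
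$$E_j=\{x\in E:t_{j-1}\le t_*<t_j\le t^*\},$$
and let $E_0$ be the rest of $E$. On $E_0$ we have $t^*-t_*<T/m$, so $|E_0|\to0$ as $m\to\infty$.

Put $q_j=f^11_{E_0\cup\dots\cup E_j}$. By (5.5) and (5.6), we may apply (5.4) on $[t_{j-1},t_j]$ with $q=q_{j-1}$. Since $f^1\lambda_{t_j}\geq1$ on $E_j$,
$$\|\lambda_{t_j}-q_j\|_1=\|\lambda_{t_j}-q_{j-1}\|_1-|E_j|\le\|\lambda_{t_{j-1}}-q_{j-1}\|_1-|E_j| .$$
Summing over $j$ gives $\|\lambda_T-q_m\|_1\le|E_0|-|E\setminus E_0|$. Since $\|q_m\|_1=|E|$, we get $\|\lambda_T\|_1\le2|E_0|$.

Letting $m\to\infty$ gives $\lambda_T=0$, hence $v_T=0$. The same argument applies at every earlier time. ∎

## 6. Convergence

We return to the original process. Define $f^n_t$ and $\mu^n_t$ by the same rescaling as $\sigma^n_t$. Put
$$u^{n,\pm}_t(x)=\frac{U^\pm_{\lfloor nt\rfloor}(\lfloor rx\rfloor)}{2d\,r^2},\qquad m^{n,\pm}_t(x)=\#\{k\le nt:c_k=\pm1,\ X_k=\lfloor rx\rfloor\}.$$
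Let $\Gamma$ be the fundamental solution on $\mathbb R^d$, with $\Delta\Gamma=\delta_0$.

### Probabilistic input

**Lemma 12.** *For every $\varepsilon>0$, the following sequences are tight:*
$$r^{-1}\max_{k\le n}|X_k|,\qquad r^{-d}\#\{k\le n:|X_k|\ge\varepsilon r\},\qquad r^{-2}\sum_{k\le n}\max_{|x|\ge\varepsilon r}u_k(x).\tag{6.1}$$
*For every $g\in C_c^\infty(\mathbb R^d\setminus\{0\})$, the following tend to $0$ in probability:*
$$\sup_{t\le1}\Big|\int g\,m_t^{n,\pm}-\int u_t^{n,\pm}\Delta g\Big|,\tag{6.2}$$
$$\sup_{t\le1}\Big|\int g\,\big(u_t^{n,+}-u_t^{n,-}-\Gamma*\mu^n_t-W^n_t\cdot\nabla\Gamma\big)\Big|.\tag{6.3}$$

*Proof.* The first sequence is tight by Proposition 10. So it suffices to work with the $R$-process, for $R=Kr$ with $K$ fixed, and to prove the claims on the event that no particle reaches $R$. Propositions 6 and 8 give
$$\Phi(\varepsilon r)\le C_{K,\varepsilon}\,r^d.\tag{6.4}$$
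This handles the second sequence. By (P1), the third has mean at most $C_\varepsilon r^{-d-2}\Theta(\varepsilon r/2)$, which is bounded by (2.3) and (6.4).

Let $g_r=g(\cdot/r)$. By (2.1),
$$r^{-d}\sum_{k\le nt,\ c_k=\pm1}\big(g_r(X_k)-\langle u_k,Lg_r\rangle\big)$$
is a martingale. Its variance is $O(r^{-d})$ by (6.4). Doob's inequality, Taylor expansion of $g$ and the tightness of (6.1) give the claim for (6.2).

For (6.3), let $\mathfrak a$ be the potential kernel if $d=2$, and minus the Green function if $d\ge3$. Then $L\mathfrak a=\delta_0$ and $\mathfrak a(x)=2d\,\Gamma(x)+\text{const}+O(|x|^{-d})$ [LL, Theorems 4.3.1 and 4.4.4]. Put $h=\Gamma*g$ and $h_r=(2dr^2)^{-1}\mathfrak a*g_r$. Let the differences fall on $g_r$ and take Riemann sums. This gives
$$r\big(h_r(x+e_i)-h_r(x)\big)-\partial_ih(x/r)\to0\quad\text{uniformly on }D_{R+1}.$$
Define $\tilde h(x)=h_r(x)-h_r(0)-r^{-1}x\cdot\nabla h(0)$. It is bounded on $D_{R+1}$, uniformly in $n$. On $D_{\varepsilon r}$ it satisfies $|\tilde h(x)|\le(C_g\varepsilon+o(1))|x|/r$. So the martingale
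$$r^{-d}\sum_{k\le nt}c_k\big(\tilde h(X_k)-\langle u_k,L\tilde h\rangle\big)$$
has variance at most
$$(C_g\varepsilon+o(1))^2r^{-2d-2}\,\mathbb ET_n+C_{g,K}\,r^{-2d}\,\Phi(\varepsilon r)\le C_g\varepsilon^2+o(1).$$
Since $\varepsilon$ is arbitrary, the martingale tends to $0$ uniformly in $t$, in probability.

We have $L\tilde h=g_r/(2dr^2)$ and $\sum_x\mu_k(x)=0$. So on our event the martingale equals
$$\int h\,\mu^n_t-W_t^n\cdot\nabla h(0)-\int g\,(u_t^{n,+}-u_t^{n,-}),$$
up to an error that tends to $0$ uniformly in $t$, in probability. Finally, $\int h\,\mu^n_t=\int g\,\Gamma*\mu^n_t$ and $\nabla h(0)=-\int g\,\nabla\Gamma$. ∎

### Identification of the limit

The next statement is deterministic.

**Proposition 13.** *Take one realization of the first $n$ particles for each $n$ in an infinite set. Suppose that the sequences (6.1) are bounded for every $\varepsilon$, that (6.2) and (6.3) tend to $0$ for every $g$, and that $W^n$ converges uniformly to a continuous path $W$. Then $W$ drives an erosion flow $w$, the map $t\mapsto\sigma[w]_t$ is continuous in $L^1$, and*
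$$\sup_{t\le1}\|\sigma_t^n-\sigma[w]_t\|_1\to0.$$

*Proof.* By Theorem 1, it suffices to prove this along a subsequence of any given subsequence. All the rescaled fields are supported in one fixed ball.

**Step 1: a change of time.** We do not yet know that the configuration cannot change in sudden bursts, so we slow time down wherever it might.

Let $b_{k,i}=r^{-2}\max_{|x|\ge r/i}u_k(x)$ and $K_i=1+\sup_n\sum_{k\le n}b_{k,i}$. Define
$$\ell^n(k/n)=\frac kn+\sum_{i\ge1}\frac{2^{-i}}{K_i}\sum_{j\le k}b_{j,i},$$
and interpolate linearly. Then $\ell^n(1)\le2$. Let $\gamma^n:[0,2]\to[0,1]$ be the inverse of $\ell^n$, extended by the value $1$.

Each $\gamma^n$ is nondecreasing, onto and $1$-Lipschitz. Along a subsequence $\gamma^n\to\gamma$ uniformly, and $\gamma$ has the same properties. A hat denotes composition with $\gamma^n$, as in $\hat\sigma^n_s=\sigma^n_{\gamma^n(s)}$. In Steps 1–4, time intervals refer to the new time $s$.

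By (P2), $u_k=O(\log r)$, so $\max_{k,i}b_{k,i}\to0$. Hence for $s<s'$,
$$0\le\hat u^{n,\pm}_{s'}-\hat u^{n,\pm}_s\le C_\varepsilon(s'-s)+o(1)\quad\text{on }\{|x|\ge\varepsilon\},\tag{6.5}$$
where $C_\varepsilon$ now depends on the sequence. Apply (6.2) with a nonnegative cutoff function and use (6.5). This gives
$$\|\hat\sigma^n_{s'}-\hat\sigma^n_s\|_1+\|\hat f^n_{s'}-\hat f^n_s\|_1\le C\varepsilon^d+C_\varepsilon(s'-s)+o(1).\tag{6.6}$$

Off the origin, $U=U_k^\pm$ is nonnegative and subharmonic. So $L(U^2)(x)\ge\frac1{2d}\sum_{y\sim x}(U(y)-U(x))^2$ there. Summing against a smooth cutoff bounds the difference quotients of $\hat u^{n,\pm}_s$ in $L^2_{\rm loc}(\mathbb R^d\setminus\{0\})$. So for each $s$ these functions are precompact in that space.

By a diagonal argument and (6.5), we may assume that for a.e. $x$,
$$\hat u^{n,\pm}_s(x)\to u_s^\pm(x)\quad\text{for all }s,$$
where $s\mapsto u_s^\pm(x)$ is nondecreasing and Lipschitz. By (6.2), $\hat m^{n,\pm}_s\to\Delta u^\pm_s$ vaguely on $\mathbb R^d\setminus\{0\}$. Put $\hat w=u^+-u^-$.

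**Step 2: particles stop only where their odometer grows.** Fix $a<b$ and a color $c$. Put $u=u^c_b-u_a^c$ and $Z=\{u=0\}$. We claim that
$$\big|Z\cap\{\hat m_b^{n,c}>\hat m_a^{n,c}\}\big|\to0.\tag{6.7}$$

The function $u$ is nonnegative and has a subharmonic version off the origin. Let $x\neq0$ be a density point of $Z$. The mean value inequality gives
$$\sup_{x+B_{\rho/2}}u\le o(1)\sup_{x+B_\rho}u\quad\text{as }\rho\to0.$$
Iterating, $\sup_{x+B_\rho}u=o(\rho^2)$. Testing against a cutoff then gives $\Delta u(x+B_\rho)=o(\rho^d)$. So the restriction of the measure $\Delta u$ to $Z$ is singular.

Consequently $Z$ is exhausted, up to a null set, by compact sets $Z'$ with $0\notin Z'$ and $\Delta u(Z')=0$. For each of them, vague convergence gives $\int_{Z'}(\hat m^{n,c}_b-\hat m^{n,c}_a)\to0$. The integrand takes nonnegative integer values, so (6.7) follows.

**Step 3: the colors converge.** Fix $s\in[0,2]$, and let $Q=(\mathbb Q\cap[0,2])\cup\{s\}$. Every subsequence has a further subsequence along which the following hold for a.e. $x$, for all $a<b$ in $Q$ and both colors $c$.

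1. If $u^c_b(x)>u^c_a(x)$, then for large $n$ the site $\lfloor rx\rfloor$ has color $c$ at some moment of $[a,b]$.
2. If $u_b^c(x)=u_a^c(x)$, then for large $n$ no particle of color $c$ stops at $\lfloor rx\rfloor$ during $(a,b]$.
3. $\liminf_n(m^{n,+}_1+m_1^{n,-})(x)<\infty$.

Statement 1 holds because $u_k(y)>0$ and $y\ne0$ force $\sigma_{k-1}(y)=c_k$. Statement 2 follows from (6.7) and Borel–Cantelli. Statement 3 follows from (6.1) and Fatou's lemma.

Fix such an $x$. Suppose $u^+(x)$ and $u^-(x)$ increase alternately on $j$ successive disjoint intervals with endpoints in $Q$. By statement 1, at least $j$ particles stop at $\lfloor rx\rfloor$ for large $n$. By statement 3, $j$ is bounded.

It follows that every time has a left and a right neighborhood on each of which one of $u^\pm(x)$ is constant. Otherwise continuity would produce arbitrarily many alternations. By compactness, $[0,2]$ splits into finitely many intervals on each of which one of $u^\pm(x)$ is constant. So $\hat w(x)$ is piecewise monotone, and $u^\pm(x)$ are its positive and negative variations.

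If $\hat w(x)$ is constant on $[0,s]$, then statement 2 gives $\hat\sigma^n_s(x)=\hat f_s^n(x)=0$ for large $n$. Otherwise, let $c=\sigma[\hat w]_s(x)$ and $c'=f[\hat w]_s(x)$.

- There is $a<s$ in $Q$ with $u^c_s(x)>u^c_a(x)$ and $u^{-c}_s(x)=u^{-c}_a(x)$. By statements 1 and 2, $\hat\sigma^n_s(x)=c$ for large $n$.
- There is $b\le s$ in $Q$ with $u^{c'}_b(x)>0=u_b^{-c'}(x)$. In the same way, $\hat f^n_s(x)=c'$ for large $n$.

By bounded convergence, $\hat\sigma^n_s\to\sigma[\hat w]_s$ and $\hat f^n_s\to f[\hat w]_s$ in $L^1$, along the whole subsequence of Step 1. By (6.6), the convergence is uniform in $s$ and the limits are $L^1$-continuous in $s$.

**Step 4: the equation.** By Step 3 and (6.3), for every $s$,
$$\hat w_s=\Gamma*\mu[\hat w]_s+W_{\gamma(s)}\cdot\nabla\Gamma\quad\text{a.e.}$$
The right side is jointly continuous in $(s,x)$ for $x\neq0$. For a.e. $x$ the two sides agree at rational $s$, hence at all $s$. We take the right side as our version of $\hat w$. It satisfies (F2) and (F3), and (6.5) gives (F1). So $\hat w$ is an erosion flow driven by $W\circ\gamma$.

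**Step 5: undoing the change of time.** Suppose $\gamma$ is constant on $[a,b]$. Then $s\mapsto\hat w_{s\wedge a}$ is also an erosion flow on $[0,b]$ driven by $W\circ\gamma$. By Theorem 1, $\hat w$ is constant on $[a,b]$.

Hence $\hat w_s=w_{\gamma(s)}$ for some $w$. The map $\gamma$ is a continuous monotone surjection of compact intervals. So continuity, finite length and piecewise monotonicity pass from $\hat w$ to $w$, and $w$ is an erosion flow driven by $W$. Also $\sigma[\hat w]=\sigma[w]\circ\gamma$, so $\sigma[w]$ is $L^1$-continuous. Since $\gamma^n$ is onto,
$$\sup_t\|\sigma^n_t-\sigma[w]_t\|_1\le\sup_s\|\hat\sigma^n_s-\sigma[\hat w]_s\|_1+\sup_s\|\sigma[w]_{\gamma(s)}-\sigma[w]_{\gamma^n(s)}\|_1\to0.\qquad∎$$

**Proof of Theorem 2.** The claim about $T_n$ is in Proposition 10.

Choose a countable family of test functions such that every $g\in C_c^\infty(\mathbb R^d\setminus\{0\})$ is a $C^2$ limit of members supported in a common compact subset of $\mathbb R^d\setminus\{0\}$. Consider $W^n$ together with the variables (6.1) for $\varepsilon=1,\frac12,\frac13,\dots$ and the variables (6.2) and (6.3) for $g$ in this family. By Proposition 10 and Lemma 12, these are jointly tight.

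By Skorokhod's theorem, every subsequence has a further subsequence along which the processes can be coupled so that all these variables converge almost surely. The bounds (6.1) extend the convergence of (6.2) and (6.3) to all $g$. So Proposition 13 applies almost surely. Thus $W$ a.s. drives an erosion flow $w$, and $\sigma^n\to\sigma[w]$ uniformly in $L^1$.

By Theorem 1, $\Sigma=\sigma[w]$ is a function of $W$ alone. To see that it is measurable, realize the coupling on a Polish space. Lusin's theorem gives compact sets, of probability arbitrarily close to one, on which the conclusion above holds and $W$ and $\lim\sigma^n$ are continuous. On the image under $W$ of such a set, the map $W\mapsto\Sigma$ has compact graph and is therefore continuous.

So the law of $(W,\Sigma)$ is determined by the law of $W$. It does not depend on the subsequence, and the whole sequence converges. ∎

## 7. Proof of Corollary 3

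Write $\mu=\mu[w]_1$, so that $|\mu|\le1_{\mathcal A}$.

**Growth.** We have $|A_n|/r_n^d=\|\sigma^n_1\|_1\Rightarrow|\mathcal A|<\infty$. Since $w_1$ has compact support, (F3) gives
$$w_1=\Gamma*\mu+W_1\cdot\nabla\Gamma.$$
This function is $C^1$ off the origin and vanishes a.e. outside $\mathcal A$. So $\nabla w_1=0$ a.e. outside $\mathcal A$. The eigenvalues of $\nabla^2\Gamma(x)$ are nonzero constants times $|x|^{-d}$. Hence for a.e. $x\notin\mathcal A$,
$$|W_1|\,|x|^{-d}\le C|\nabla\Gamma*\mu(x)|\le C|\mathcal A|^{1/d}.$$
Because $W_1\ne0$ a.s., this forces $|\mathcal A|>0$. We may choose such an $x$ with $|x|^d\le C|\mathcal A|$, and then
$$|\mathcal A|\ge C^{-1}|W_1|^{d/(d+1)}.$$
So $|\mathcal A|$ is an unbounded random variable. In particular it is not constant.

**Radius.** The upper bound is Proposition 10. The lower bound follows from the volume.

**Territories.** Test (F3) against $1$ and against $x$. This gives $\int\mu=0$ and $\int x\,\mu=W_1\ne0$. So $\mu$ takes each of the values $\pm1$ on a set of positive volume, and $\Sigma_1=\mu$ on those sets.

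The laws of $\sigma^n_1$ are tight in $L^1$, and translations act equicontinuously on compact subsets of $L^1$. Hence
$$\max_{|z|\le\rho_n}\|\sigma_1^n(\cdot+z/r_n)-\sigma^n_1\|_1\to0\quad\text{in probability}.$$
Dividing by $|A_n|/r_n^d$ gives the claim.

**Symmetry.** Suppose $W$ drives $w$, and let $O\in O(d)$ and $\lambda>0$. Then $\lambda^{d+1}OW$ drives $\lambda^2w_t(O^{-1}x/\lambda)$. Erosion flows are also preserved by linear changes of time. Theorem 1 and the rotation and scaling invariance of Brownian motion give both claims. ∎
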